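\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmarginratio=1:1]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The Berezin inequality on convex domains]{The Berezin inequality on convex domains:\\
Riesz means of order $1/2$ and the optimal remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Larson showed that on a convex domain in $\R^n$ a multiple of the perimeter can be subtracted from Berezin's bound for the Dirichlet Riesz means of order $\sigma\ge 3/2$. We determine the optimal multiple for all $n\ge2$ and $\sigma\ge3/2$. For $n\ge3$ we also extend the inequality to all $\sigma\ge1/2$ and slightly below, with an explicit constant if $\sigma>1/2$. In these dimensions even the bound without remainder was known only down to an unspecified exponent less than one.

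The main step is a proof of Berezin's inequality of order $1/2$ on every bounded star-shaped domain in $\R^n$, $n\ge3$. It implies P\'olya's conjecture for cylinders over such domains. It also shows that, for every $\sigma>0$, the convex sets of unit volume which maximize the Riesz mean converge to a ball in the semiclassical limit.
\end{abstract}

\maketitle

\section{Introduction}

For a bounded open set $\Omega\subset\R^n$, $n\geq 2$, denote by $0<\lambda_1\le\lambda_2\le\dots$ the eigenvalues of the Dirichlet Laplacian $-\Delta_\Omega$, counted with multiplicity. This paper concerns upper bounds for the Riesz means
\[
S_\sigma(\Lambda)=\Tr(-\Delta_\Omega-\Lambda)_-^\sigma=\sum_{\lambda_k<\Lambda}(\Lambda-\lambda_k)^\sigma,\qquad \sigma\ge0,\ \Lambda>0.
\]
If $\Omega$ is Lipschitz and $\sigma>0$, then by \cite{FL1}
\[
S_\sigma(\Lambda)=L_{\sigma,n}|\Omega|\Lambda^{\sigma+n/2}-\tfrac14L_{\sigma,n-1}|\partial\Omega|\Lambda^{\sigma+(n-1)/2}+o(\Lambda^{\sigma+(n-1)/2})
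\]
as $\Lambda\to\infty$, where $L_{\sigma,n}=(4\pi)^{-n/2}\,\Gamma(\sigma+1)/\Gamma(\sigma+1+n/2)$. Berezin's inequality \cite{Be,LY} states that
\begin{equation}\label{eq:Berezin}
S_\sigma(\Lambda)\le L_{\sigma,n}|\Omega|\Lambda^{\sigma+n/2}\qquad\text{for all }\Lambda>0
\end{equation}
when $\sigma\ge1$. The same statement for $\sigma=0$ is P\'olya's conjecture.

Suppose that $\Omega$ is convex, with inradius $r_\Omega$. Then
\begin{equation}\label{eq:HP}
\lambda_1\ge\frac{\pi^2}{4r_\Omega^2}\qquad\text{and}\qquad r_\Omega|\partial\Omega|\le n|\Omega|,
\end{equation}
see \cite{Pr,Lar}. Let $C(\sigma,n)$ be the supremum of the numbers $C$ such that
\begin{equation}\label{eq:twoterm}
S_\sigma(\Lambda)\le L_{\sigma,n}|\Omega|\Lambda^{\sigma+n/2}-C\,L_{\sigma,n-1}|\partial\Omega|\Lambda^{\sigma+(n-1)/2}
\end{equation}
for all bounded convex domains $\Omega\subset\R^n$ and all $\Lambda>\pi^2/(4r_\Omega^2)$. Building on work of Weidl \cite{We} and of Geisinger, Laptev and Weidl \cite{GLW}, Larson \cite[Theorem~1.1]{Lar} proved that $C(\sigma,n)>0$ for $\sigma\ge3/2$, and gave upper and lower bounds for this constant. Our main result identifies the constant in the whole of Larson's range, and lowers the exponent from $3/2$ to below $1/2$.

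\begin{theorem}\label{thm:main}
\textup{(i)} Let $n\ge2$ and $\sigma\ge3/2$. For every bounded convex domain $\Omega\subset\R^n$ and every $\Lambda>0$,
\begin{equation}\label{eq:sharp}
S_\sigma(\Lambda)\le L_{\sigma,n}\Bigl(|\Omega|-\frac{\pi\,|\partial\Omega|}{2n\sqrt\Lambda}\Bigr)_{\!+}\Lambda^{\sigma+n/2}.
\end{equation}
Consequently
\[
C(\sigma,n)=\frac{\sqrt\pi\,\Gamma(\sigma+\frac{n+1}2)}{4n\,\Gamma(\sigma+1+\frac n2)}.
\]
\textup{(ii)} Let $n\ge3$. There is $\sigma_n<1/2$ such that $C(\sigma,n)>0$ for all $\sigma>\sigma_n$. For $1/2<\sigma<3/2$,
\begin{equation}\label{eq:explicit}
C(\sigma,n)\ge\frac{\sqrt\pi\,\Gamma(\sigma+\frac{n+1}2)}{4n\,\Gamma(\sigma-\frac12)\,\Gamma(\frac{n+5}2)}.
\end{equation}
\end{theorem}

The value in (i) is Larson's upper bound. Table~\ref{tbl} compares it with his lower bound.

\begin{table}[ht]
\begin{tabular}{|l|ccccc|}
\hline
$n$ & 2&3&4&5&6\\
\hline
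lower bound in \cite{Lar} &0.0846&0.0538&0.0391&0.0305&0.0247\\
Theorem~\ref{thm:main}(i) &0.1333&0.0818&0.0571&0.0430&0.0339\\
\hline
\end{tabular}
\vspace{4pt}
\caption{The constant $C(3/2,n)$, to four decimals.}\label{tbl}
\end{table}

Part (ii) rests on the following theorem, which does not require convexity.

\begin{theorem}\label{thm:half}
Let $n\ge3$ and let $\Omega\subset\R^n$ be a bounded domain which is star-shaped with respect to one of its points. Then
\[
S_{1/2}(\Lambda)<L_{1/2,n}|\Omega|\Lambda^{(n+1)/2}\qquad\text{for all }\Lambda>0.
\]
\end{theorem}

The exponent $1/2$ is the one needed to apply Laptev's product argument \cite{La} with a one-dimensional factor. The corresponding statement in \cite{Lar} requires a factor of dimension at least three.

\begin{corollary}\label{cor:cyl}
Let $\Omega$ be as in Theorem~\ref{thm:half} and let $h>0$. Then $\Omega\times(0,h)$ satisfies P\'olya's conjecture. If $\Omega$ is convex and $\Lambda>\pi^2/(4r_\Omega^2)$, the number of eigenvalues of this cylinder below $\Lambda$ is at most
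\[
L_{0,n+1}\,h|\Omega|\Lambda^{(n+1)/2}-C(1/2,n)\,L_{0,n}\,h|\partial\Omega|\Lambda^{n/2}.
\]
\end{corollary}

\begin{proof}
The eigenvalues are $\lambda_k+\pi^2j^2/h^2$ with $j,k\ge1$, so at most $(h/\pi)S_{1/2}(\Lambda)$ of them lie below $\Lambda$. Apply Theorems~\ref{thm:half} and~\ref{thm:main}(ii), and use $L_{1/2,m}=\pi L_{0,m+1}$.
\end{proof}

The closest earlier results are those of Frank and Larson. Let $\sigma_n$ be the infimum of the $\sigma\ge0$ for which \eqref{eq:Berezin} holds on all bounded convex domains in $\R^n$. This will be the number $\sigma_n$ in Theorem~\ref{thm:main}.

\begin{theorem}[\cite{FL2}, Theorems 1.1, 1.5 and 4.5]\label{thm:FL}
For every $n\ge1$ one has $\sigma_n<1$. For $n\ge2$ the following hold.
\begin{enumerate}
\item[(a)] If $\sigma_n>(\sigma_{n-1}-\frac12)_+$, then there are a bounded convex domain and a $\Lambda>0$ for which \eqref{eq:Berezin} with $\sigma=\sigma_n$ is an equality.
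\item[(b)] If $\sigma>\sigma_n$, there is $c>0$ such that, for all bounded convex domains and all $\Lambda>0$,
\[
S_\sigma(\Lambda)\le\bigl(L_{\sigma,n}|\Omega|\Lambda^{\sigma+n/2}-c\,|\partial\Omega|\Lambda^{\sigma+(n-1)/2}\bigr)_+.
\]
\end{enumerate}
\end{theorem}

No numerical values for $1-\sigma_n$ or $c$ are given in \cite{FL2}. In a recent preprint, Tang and Wang \cite{TW} prove P\'olya's conjecture for simply connected planar domains. This gives $\sigma_2=0$, which is why Theorem~\ref{thm:main}(ii) is stated only for $n\ge3$. Their method is two-dimensional, and our proofs do not use it. We use Theorem~\ref{thm:FL} only for the case $\sigma\le1/2$ of Theorem~\ref{thm:main}(ii), where our constants are not explicit. We do not determine $\sigma_n$ for $n\geq3$, nor the value of $C(\sigma,n)$ for $\sigma<3/2$.

Inequality \eqref{eq:Berezin} of order $1/2$ for convex sets in $\R^{n-1}$ is the hypothesis of a conditional result of Frank and Larson \cite[Theorem~1.3]{FL3}. Theorem~\ref{thm:half} verifies this hypothesis in the Dirichlet case, and so we obtain the following.

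\begin{corollary}
Let $n\ge4$ and $\sigma>0$. For $\Lambda>0$ let $\Omega_\Lambda$ maximize $S_\sigma(\Lambda)$ among convex domains of unit volume in $\R^n$. As $\Lambda\to\infty$, suitable translates of $\Omega_\Lambda$ converge to a ball in the Hausdorff distance.
\end{corollary}

This was known for $\sigma\ge1/2$ \cite{FL2}. The case $n=2$ is in \cite{FL2}, and the case $n=3$ follows from \cite{FL3,TW}.

Theorem~\ref{thm:half} is proved in Section~\ref{sec:half}. We compare $-\Delta_\Omega$, written in polar coordinates, with a one-dimensional matrix Schr\"odinger operator, and use a trace inequality for its Jost determinant. The approach goes back to the trace formulae of Buslaev and Faddeev \cite{BF} and to their use for matrix potentials by Laptev and Weidl \cite{LW}. On the whole line the formula of order $1/2$ gives a \emph{lower} bound with the semiclassical constant. Our observation is that the sign reverses if the potential is monotone and each component satisfies a Dirichlet condition, possibly at its own endpoint. Monotone operator-valued potentials were used earlier for bounds of Calogero type by Laptev, Read and Schimmer \cite{LRS}. Section~\ref{sec:convex} contains the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:ind} an application to individual eigenvalues.

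\section{A Berezin inequality of order $1/2$ for star-shaped domains}\label{sec:half}

\subsection{A trace inequality for monotone potentials}
Let $\K=\K_1\oplus\dots\oplus\K_m$ be a finite-dimensional Hilbert space, let $P_j$ be the orthogonal projection onto $\K_j$, and let $R_1,\dots,R_m>0$. Put $Q(r)=\sum_{R_j>r}P_j$. Let $r\mapsto V(r)$ be a non-decreasing family of Hermitian operators on $\K$ which vanishes for $r\le0$. In the space $\{\varphi\in L^2(\R;\K):Q\varphi=\varphi\}$ consider the operator defined by the form
\[
\mathfrak h[\varphi]=\int_\R\bigl(|\varphi'|^2-\langle\varphi,V\varphi\rangle\bigr)\,dr,\qquad \varphi\in H^1(\R;\K),\quad Q\varphi=\varphi .
\]
Thus $P_j\varphi$ lives on $(-\infty,R_j)$ and vanishes at $R_j$. The negative spectrum is discrete, and we write it as $\{-\kappa_i^2\}$ with $\kappa_i>0$, repeated according to multiplicity.

For $\kappa\in\mathbb C$ let $\Phi_j(r,\kappa)$ be the operator-valued solution of
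\begin{equation}\label{eq:ode}
\Phi_j''=\kappa^2\Phi_j-QV\Phi_j\quad(r<R_j),\qquad \Phi_j(R_j)=0,\quad\Phi_j'(R_j)=-P_j,
\end{equation}
extended by zero to $r>R_j$. Then $\Phi_j=\Phi_jP_j$. Since $Q$ is non-increasing, we also have $Q\Phi_j=\Phi_j$, and $Q\Phi_j'=\Phi_j'$ almost everywhere.

\begin{lemma}\label{lem:trace}
With this notation,
\[
\sum_i\kappa_i\le\frac14\int_\R\Tr(QV)\,dr-\frac1{2\pi}\int_0^\infty J(k)\,dk,\qquad
J(k)=\sum_j\int_\R\Tr\bigl(\Phi_j(r,ik)^*\,dV(r)\,\Phi_j(r,ik)\bigr).
\]
\end{lemma}

\begin{proof}
Put $\Phi=\sum_je^{-\kappa R_j}\Phi_j$ and $G=e^{\kappa r}\Phi$. For $r<0$ the operator $e^{\kappa r}(\kappa\Phi-\Phi')$ is independent of $r$, and we call it $F(\kappa)$. With $\gamma(t)=\int_0^{t_+}e^{-2\kappa s}ds$, equation \eqref{eq:ode} gives
\[
F(\kappa)=I-\int_\R QVG\,dr,\qquad
G(r)=\sum_j\gamma(R_j-r)P_j-\int_r^\infty\gamma(s-r)\,(QVG)(s)\,ds .
\]
For $\operatorname{Re}\kappa\ge0$ we have $|\gamma(t)|\le\min\{t_+,1/|\kappa|\}$, and $QV$ is bounded with compact support. Iterating the Volterra equation shows that $f=\det F$ is entire, that it is bounded on $\{\operatorname{Re}\kappa\ge0\}$, and that
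\begin{equation}\label{eq:fasymp}
f(\kappa)=1-\frac1{2\kappa}\int_\R\Tr(QV)\,dr+O(\kappa^{-2})\qquad\text{as }\kappa\to+\infty.
\end{equation}

An eigenfunction $\varphi$ with eigenvalue $-\kappa^2$, $\kappa>0$, equals $\Phi\xi$ for $\xi=-\sum_je^{\kappa R_j}P_j\varphi'(R_j-)$. Its decay at $-\infty$ means that $F(\kappa)\xi=0$. Hence $f$ vanishes at each $\kappa_i$ to order at least the multiplicity.

Now let $\kappa=ik$ with $k$ real, let $\xi\in\K$, and put $\varphi=\Phi\xi$ and
\[
\mathcal E=|\varphi'|^2+k^2|\varphi|^2+\langle\varphi,V\varphi\rangle .
\]
Since $Q\varphi'=\varphi'$, we have $\langle\varphi',QV\varphi\rangle=\langle\varphi',V\varphi\rangle$. The component $P_j\varphi'$ is continuous except at $R_j$, where its norm drops from $|P_j\xi|$ to $0$. Therefore
\begin{equation}\label{eq:energy}
d\mathcal E=\langle\varphi,dV\varphi\rangle-\sum_j|P_j\xi|^2\,\delta_{R_j}.
\end{equation}
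The function $\operatorname{Im}\langle\varphi,\varphi'\rangle$ is continuous, because $P_j\varphi(R_j)=0$, and its derivative vanishes, because $Q\varphi=\varphi$. It is thus identically zero. It follows that $|F(ik)\xi|^2=\mathcal E(r)$ for $r<0$. As $\mathcal E=0$ for large $r$, \eqref{eq:energy} yields
\[
F(ik)^*F(ik)=I-\int_\R\Phi^*\,dV\,\Phi .
\]
From $\log(1-x)\le-x$ and $\Phi_j=\Phi_jP_j$ we get $\log|f(ik)|\le-J(k)/2$. The function $J$ is even and non-negative. For $\kappa>0$, the Poisson--Jensen inequality for bounded analytic functions in a half-plane gives
\[
\log|f(\kappa)|\le\sum_i\log\Bigl|\frac{\kappa-\kappa_i}{\kappa+\kappa_i}\Bigr|-\frac1\pi\int_0^\infty\frac{\kappa}{\kappa^2+k^2}\,J(k)\,dk .
\]
Multiply by $\kappa$, let $\kappa\to\infty$, and use \eqref{eq:fasymp} and monotone convergence.
\end{proof}

\subsection{Reduction to a scalar inequality}
For the rest of this section $n\ge3$ and $b=(n-1)/2$, and $d\omega$ is the normalized measure on $\Sph$. The operator $A=-\Delta_{\Sph}+b(b-1)$ is non-negative. Its eigenvalues are $a_\ell^2=(\ell+b)(\ell+b-1)$, $\ell\ge0$, and we denote their multiplicities by $m_\ell$. Note that $a_0<b<a_1$ and $a_{\ell+1}-a_\ell\ge1$. Define
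\[
V(r)=\mathbf 1_{\{r\ge b\}}\,(1-r^{-2}A)_+,\qquad v(r)=\Tr V(r),\qquad w(r)=\|V(r)\|_2,
\]
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. All three are non-decreasing.

We can write $dV=Y\,dv$, where $Y(r)\ge0$ is a function of $A$ with trace one. At the atom $r=b$ it is the projection onto the constants. For $r>b$ with $a_L<r<a_{L+1}$ it is proportional to $A\mathbf 1_{\{A\le a_L^2\}}$. Thus, $dv$-almost everywhere on $(a_L,a_{L+1})$,
\begin{equation}\label{eq:mu}
\|Y(r)\|=\frac1{\mu_L},\qquad\text{where}\quad \mu_0=1,\quad \mu_L=a_L^{-2}\sum_{\ell\le L}m_\ell a_\ell^2\quad(L\ge1).
\end{equation}
Set $\beta(r,R)=w(R)\|Y(r)\|^{1/2}$, and
\[
U(R)=\int_{[b,R]}(R-r)\min\Bigl\{1,\ \frac1{10}+\frac25\,\beta(r,R)\,(R-r)^2\Bigr\}\,dv(r),
\]
with $U(R)=0$ for $R\le b$.

\begin{lemma}\label{lem:reduction}
Let $E_1,\dots,E_m$ be a measurable partition of $\Sph$, let $p_j=\int_{E_j}d\omega$, and let $R_j>0$. If the open set $\Omega$ is contained in $\bigcup_j\{r\omega:\omega\in E_j,\ 0\le r<R_j\}$, then
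\[
S_{1/2}(1)\le\frac14\sum_jp_jU(R_j).
\]
\end{lemma}

\begin{proof}
Let $P_j$ be multiplication by $\mathbf 1_{E_j}$ in $L^2(\Sph)$. Let $\mathcal V$ be the range of $V(\max_jR_j)$, and put $\K_j=P_j\mathcal V$. The space $\K=\bigoplus_j\K_j$ is finite-dimensional and contains $\mathcal V$. It is therefore invariant under all $P_j$ and all $V(r)$ with $r\le\max_jR_j$, and these $V(r)$ vanish on $\K^\perp$. Larger values of $r$ play no role, so Lemma~\ref{lem:trace} applies.

\emph{Step 1: $S_{1/2}(1)\le\sum_i\kappa_i$.} Fix $\kappa\in(0,1)$ and $u\in H^1_0(\Omega)$, extended by zero. Put
\[
\varphi(r)=r^bu(r\,\cdot)\quad(r\ge b),\qquad\varphi(r)=e^{\kappa(r-b)}\varphi(b)\quad(r<b).
\]
In this step norms on the sphere are taken with respect to surface measure. Expand the non-negative integral $\int_{|x|<b}|\nabla u+(1-\kappa)xu/b|^2dx$ and integrate the cross term by parts. Since $n/b\ge2$, this gives
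\[
\int_{|x|<b}\bigl(|\nabla u|^2-(1-\kappa^2)|u|^2\bigr)dx\ge-(1-\kappa)|\varphi(b)|^2 .
\]
In polar coordinates,
\[
\int_{|x|>b}|\nabla u|^2dx=|\varphi(b)|^2+\int_b^\infty\bigl(|\varphi'|^2+r^{-2}|A^{1/2}\varphi|^2\bigr)dr .
\]
Moreover, $\kappa|\varphi(b)|^2=\int_{-\infty}^b(|\varphi'|^2+\kappa^2|\varphi|^2)\,dr$, and $r^{-2}A-1\ge-V(r)$ for $r\ge b$. Together these give
\[
\int_\Omega\bigl(|\nabla u|^2-(1-\kappa^2)|u|^2\bigr)dx\ge\int_\R\bigl(|\varphi'|^2+\kappa^2|\varphi|^2-\langle\varphi,V\varphi\rangle\bigr)dr .
\]
We have $Q\varphi=\varphi$. Projecting $\varphi$ onto $\K$ preserves this property and does not increase the right-hand side. By the variational principle,
\[
\#\{k:\lambda_k<1-\kappa^2\}\le\#\{i:\kappa_i>\kappa\}.
\]
Integration over $\kappa\in(0,1)$ completes the step.

\emph{Step 2: the two terms in Lemma~\ref{lem:trace}.} The integral kernel of a finite-rank function $X$ of $A$ is constant on the diagonal, so $\Tr(P_jX)=p_j\Tr X$. In particular,
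\begin{equation}\label{eq:first}
\int_\R\Tr(QV)\,dr=\sum_jp_j\int_0^{R_j}v\,dr=\sum_jp_j\int_{[b,R_j]}(R_j-r)\,dv(r).
\end{equation}
Let $k>0$ and $t=R_j-r>0$, and write $\Phi_j(r,ik)=k^{-1}\sin(kt)P_j+\Psi$. Then $\Psi$ has zero Cauchy data at $t=0$, satisfies $Q\Psi=\Psi$, and solves
\[
\Psi''+k^2\Psi+QV\Psi=-k^{-1}\sin(kt)\,QVP_j .
\]
The right-hand side has Hilbert--Schmidt norm at most $\sqrt{p_j}\,w(R_j)\,t$. Let $\mathcal E=\|\Psi'\|_2^2+k^2\|\Psi\|_2^2+\Tr(\Psi^*V\Psi)$. Since $V$ decreases as $t$ increases, the computation leading to \eqref{eq:energy} gives
\[
\mathcal E(t)\le2\sqrt{p_j}\,w(R_j)\int_0^ts\sqrt{\mathcal E(s)}\,ds .
\]
Hence $\|\Psi'\|_2\le\sqrt{\mathcal E}\le\sqrt{p_j}\,w(R_j)t^2/2$, and so $\|\Psi\|_2\le\sqrt{p_j}\,w(R_j)t^3/6$. With $\beta=\beta(r,R_j)$ we conclude that
\[
\|Y(r)^{1/2}\Phi_j(r,ik)\|_2\ge\sqrt{p_j}\,\Bigl(\frac{|\sin kt|}k-\frac{\beta t^3}6\Bigr)_{\!+}.
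\]
We substitute $y=kt$ and use $(x-\eps)_+^2\ge x^2-2\eps x$ for $x,\eps\ge0$, together with
\[
\int_0^\pi\frac{\sin^2y}{y^2}\,dy=1.418\ldots,\qquad\int_0^\pi\frac{\sin y}y\,dy=1.851\ldots
\]
The result is
\[
\frac2\pi\int_0^\infty\|Y^{1/2}\Phi_j\|_2^2\,dk\ge\frac{2p_jt}\pi\int_0^\pi\Bigl(\frac{\sin y}y-\frac{\beta t^2}6\Bigr)_{\!+}^2dy\ge p_j\,t\Bigl(\frac9{10}-\frac25\beta t^2\Bigr)_{\!+}.
\]
Integrate with respect to $dv$, sum over $j$, and insert this and \eqref{eq:first} into Lemma~\ref{lem:trace}.
\end{proof}

\subsection{Comparison with the Weyl term}
Put
\[
c_n=\frac4{(n+1)\,(n-1)!},\qquad v_0(r)=c_nr^{n-1},\qquad W(R)=\int_0^Rv_0\,dr .
\]
By the duplication formula for $\Gamma$, we have $W(R)=4L_{1/2,n}|B_R|$, where $B_R$ is a ball of radius $R$.

\begin{lemma}\label{lem:scalar}
For each $n\ge3$ there is $\delta>0$ such that $U(R)\le(W(R)-\delta)_+$ for all $R>0$.
\end{lemma}

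For $n\ge6$ this would hold even without the term involving $J$. For $n=3,4,5$ the function $v$ can exceed $v_0$, and that term is needed to make up the difference.

\begin{proof}
We may assume $R>b$. With $x=L+b$, the dimension formula for spherical harmonics and induction on $L$ give
\begin{equation}\label{eq:sums}
N_L:=\sum_{\ell\le L}m_\ell=\frac{2x}{(n-1)!}\prod_{j=1}^{n-2}(x+j-b),\qquad
\sum_{\ell\le L}m_\ell a_\ell^2=\frac b{b+1}(x^2-1)N_L .
\end{equation}
In particular $\mu_L=\frac b{b+1}\frac{x+1}xN_L$ for all $L\ge0$.

We first derive a bound for Riesz means on the sphere which is due to Buoso, Luzzini, Provenzano and Stubbe \cite{BLPS}. Let $y=x^2-(n-2)(n-3)/12$ and $\theta=(n-1)(6-n)_+/12$. The inequality of arithmetic and geometric means, applied to $x^2\prod_{j=1}^{n-2}(x^2-(j-b)^2)$, gives $N_L\le2y^b/(n-1)!$. For $a_L^2\le z\le a_{L+1}^2$, \eqref{eq:sums} and Young's inequality now yield
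\[
\Tr(z-A)_+\le N_L\Bigl(z+\theta-\frac{b}{b+1}\,y\Bigr)\le c_n(z+\theta)^{b+1}.
\]
For $0\le z\le a_0^2$ the trace is zero. This bound and its integral in $z$ show that
\begin{equation}\label{eq:vw}
v(r)\le v_0(r)\Bigl(1+\frac\theta{r^2}\Bigr)^{b+1},\qquad w(r)^2\le\frac{2v_0(r)}{b+2}\Bigl(1+\frac\theta{r^2}\Bigr)^{b+2}.
\end{equation}

\emph{The case $n\ge6$.} Here $\theta=0$, so $U(R)\le\int_b^Rv\,dr\le W(R)-W(b)$.

\smallskip
In the remaining cases we use the following remark. Suppose that $\beta(r,R)\le\beta_0$ for $dv$-almost all $r\in[R-T,R]$, where $\beta_0T^2\le9/4$. Let $g(t)=t(\frac9{10}-\frac25\beta_0t^2)$ on $[0,T]$ and $g(t)=0$ for $t>T$. Then $\chi(t)=t-g(t)$ is non-decreasing on $[0,\infty)$, and
\begin{equation}\label{eq:chi}
U(R)\le\int_{[b,R]}\chi(R-r)\,dv(r)=\int_0^\infty v\bigl((R-t)-\bigr)\,d\chi(t).
\end{equation}
The last expression shows that $v$ may be replaced here by a majorant.

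\smallskip
\emph{The cases $n=4,5$.} We claim that $T=1$ and $\beta_0=8/5$ are admissible. If $a_L<r<a_{L+1}$ and $R\le r+1$, then $R^2\le a_{L+2}^2=(x+1)(x+2)=:z$. By \eqref{eq:mu}, \eqref{eq:sums} and \eqref{eq:vw}, $\beta(r,R)^2$ is at most
\[
\frac{8\,(1+\frac1{2z})^{7/2}z^{3/2}}{21\,(x+1)(x^2-\frac14)}\quad(n=4),\qquad\qquad
\frac{(1+\frac1{3z})^4z^2}{4x(x+1)(x^2-1)}\quad(n=5).
\]
Both expressions decrease in $x$, as is seen by writing them in terms of $1/x$. At $x=b$ they equal $2.39\ldots$ and $2.23\ldots$, which proves the claim.

For the resulting $g$ we have $g(t)\ge t/4$ on $[0,1]$, $\int g\,dt=0.29$ and $\int tg\,dt=0.172<\frac35\int g\,dt$. By \eqref{eq:vw}, $v\le v_0+\eps$ on $[b,\infty)$, where $\eps(r)=r/5$ for $n=4$ and $\eps(r)=r^2/33$ for $n=5$. (It suffices to check this at $r=b$, since $r^2((1+\theta/r^2)^{b+1}-1)$ is decreasing.) Using the majorant $(v_0+\eps)\mathbf 1_{[b,\infty)}$ in \eqref{eq:chi}, we obtain
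\[
U(R)-W(R)\le\int_b^R\eps\,dr-W(b)-(v_0+\eps)(b)\,g(R-b)-\int_b^Rg(R-r)\,v_0'(r)\,dr .
\]
If $t=R-b\le1$, the right-hand side is at most
\[
\frac{3t}{10}+\frac{t^2}{10}-\frac{27}{160}-\frac{3t}{16}-\frac{9t^2}{80}\quad(n=4),\qquad\qquad
\frac{19t}{99}-\frac8{45}-\frac t9\quad(n=5).
\]
If $R\ge b+1$, the last integral is at least $0.29\,v_0'(R-\frac35)$ by Jensen's inequality. The right-hand side is then at most
\[
\frac{R^2}{10}-\frac{63}{160}-0.116\Bigl(R-\frac35\Bigr)^2\quad(n=4),\qquad\qquad
\frac{R^3}{99}-\frac8{45}-\frac{0.29}9\Bigl(\frac{4R}5\Bigr)^3\quad(n=5).
\]
All four expressions are less than $-1/20$.

\smallskip
\emph{The case $n=3$.} Now $b=1$, $W(R)=R^3/6$, $\mu_L=a_{L+1}^2/2$, and $v=1$ on $[1,\sqrt2]$. By \eqref{eq:vw}, $w(R)^2\le(R^2+2)/3$ for $R\ge\sqrt2$. If $L\ge1$, $a_L<r<a_{L+1}$ and $r\le R\le r+5/4$, then $a_{L+1}\ge\sqrt6$ and hence
\begin{equation}\label{eq:beta3}
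\beta(r,R)^2\le\frac{2\bigl((a_{L+1}+\frac54)^2+2\bigr)}{3a_{L+1}^2}\le\frac{(\sqrt6+\frac54)^2+2}9<\frac{16}9 .
\end{equation}

For $R\le\sqrt2$ we have $U(R)-W(R)\le R-1-R^3/6\le\frac{2\sqrt2}3-1<-0.057$.

Next let $R=\sqrt2+y\le9/4$ with $y\ge0$. By \eqref{eq:beta3}, the minimum in the definition of $U$ is at most $1/2$ for $r>\sqrt2$. Since $R<a_2$, it follows that $U(R)\le R-1+3y^2/(2R)$. Using $y^2(1-\sqrt2y)\le2/27$ we get
\[
U(R)-W(R)\le\frac{2\sqrt2}3-1+\frac{y^2(1-\sqrt2\,y)}{2R}<-0.03 .
\]

For $R>9/4$ we need information about $\eps=v-v_0$ on $[1,\infty)$. By \eqref{eq:sums},
\[
\eps(r)=\frac{\ell^2-(r^2-\ell^2)^2}{2r^2}\qquad\text{for }a_{\ell-1}\le r\le a_\ell,\quad r\ge1 .
\]
Thus $\eps\ge0$, $\eps\le1/2$ for $\ell=1$, and $\eps\le\ell^2-\ell\sqrt{\ell^2-1}\le4-2\sqrt3$ for $\ell\ge2$. In particular $\eps<0.54$. For $\ell\ge2$,
\[
\int_{a_{\ell-1}}^{a_\ell}\eps\,dr=\frac14\int_{-1}^1(1-y^2)\Bigl(1+\frac y\ell\Bigr)^{-3/2}dy\le4\sqrt6-\frac{20\sqrt2}3<\frac38,
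\]
because by convexity the integral is largest for $\ell=2$.

Consider $H(s)=\int_1^sv\,dr-W(s)-3s/8$, so that $H'=\eps-3/8$. On $[1,\sqrt2]$ we have $H(s)=5s/8-1-s^3/6<-0.53$, and $H(a_1)<-0.587$. The intervals $[a_{\ell-1},a_\ell]$ have length at least one, so $H(a_\ell)$ decreases for $\ell\ge1$. Within such an interval with $\ell\ge2$, the function $H$ exceeds its initial value by at most
\[
\max_{t\ge0}\bigl(\min\{0.54\,t,\tfrac38\}-\tfrac38t\bigr)<0.115 .
\]
Hence $H<-0.47$ on $[1,\infty)$.

For $R>9/4$ the interval $[R-5/4,R]$ does not contain the atom of $dv$. By \eqref{eq:beta3} we may therefore take $T=5/4$ and $\beta_0=4/3$ in \eqref{eq:chi}. Then $\int g\,dt>0.377$ and $\int tg\,dt<0.261$. The measure $d\chi$ has mass $T$ on $[0,T]$ and equals $dt$ on $(T,\infty)$. Using $v\le v_0+0.54$ on $[R-T,R]$, we find
\begin{align*}
U(R)-W(R)&\le H(R-T)+\tfrac38(R-T)+0.54\,T-\int_0^Tg(t)(R-t)\,dt\\
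&\le(0.375R-0.26375)-(0.377R-0.261)<-0.002 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
After scaling and translating, $\Lambda=1$ and $\Omega=\{r\omega:0\le r<\varrho(\omega)\}$, where $\varrho$ is positive, bounded and measurable. Apply Lemmas~\ref{lem:reduction} and~\ref{lem:scalar} to simple functions which converge to $\varrho$ uniformly from above. In the limit,
\[
S_{1/2}(1)\le\frac14\int_{\Sph}\bigl(W(\varrho(\omega))-\delta\bigr)_+\,d\omega<\frac14\int_{\Sph}W(\varrho(\omega))\,d\omega=L_{1/2,n}|\Omega|.\qedhere
\]
\end{proof}

\section{The remainder term for convex domains}\label{sec:convex}

In this section $\Omega\subset\R^n$, $n\ge2$, is a bounded convex domain with outer unit normal $\nu$. We use the identity of Aizenman and Lieb \cite{AL},
\begin{equation}\label{eq:AL}
\frac{S_{\sigma+\alpha}(\Lambda)}{\Gamma(\sigma+\alpha+1)}=\frac1{\Gamma(\alpha)}\int_0^\Lambda(\Lambda-E)^{\alpha-1}\frac{S_\sigma(E)}{\Gamma(\sigma+1)}\,dE,\qquad\alpha>0 .
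\end{equation}
The Weyl terms satisfy the same identity. Consequently, in any dimension, a bound $S_\sigma(\Lambda)\le L_{\sigma,n}\psi(\Lambda)\Lambda^{\sigma+n/2}$ with $\psi$ non-decreasing passes to all larger $\sigma$.

By this remark and scaling, it suffices to prove \eqref{eq:sharp} for $\sigma=3/2$ and $\Lambda=1$. In terms of
\[
s=\frac{\pi|\partial\Omega|}{2n|\Omega|},\qquad q=\frac{S_{3/2}(1)}{L_{3/2,n}|\Omega|},
\]
the claim is that $q\le(1-s)_+$. For small $s$ we slice $\Omega$ into chords, as in \cite{We,GLW,Lar}. For the other values of $s$ we use the heat trace. Both bounds lead to the volume of a set $\Omega\ominus K=\{x:x+K\subset\Omega\}$, which is controlled by a standard consequence of Minkowski's inequality.

\begin{lemma}\label{lem:erosion}
If $K\subset\R^n$ is compact and non-empty, and $h_K(\nu)=\max_{y\in K}y\cdot\nu$, then
\[
\frac{|\Omega\ominus K|}{|\Omega|}\le\Bigl(1-\frac{2s}\pi\,\frac1{|\partial\Omega|}\int_{\partial\Omega}h_K(\nu)\,dS\Bigr)_{\!+}^{n}.
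\]
\end{lemma}

\begin{proof}
We may assume that the convex set $D=\Omega\ominus K$ is non-empty. The support functions satisfy $h_D+h_K\le h_\Omega$. By Minkowski's first inequality \cite[Section~7.2]{Sch},
\[
n|D|^{1/n}|\Omega|^{1-1/n}\le\int_{\partial\Omega}h_D(\nu)\,dS\le n|\Omega|-\int_{\partial\Omega}h_K(\nu)\,dS.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:small}
The bound $q\le1-s$ holds if $n\in\{2,3\}$ and $s\le1/3$, and if $n\ge4$ and $s\le2/3$.
\end{lemma}

\begin{proof}
We begin with the inequality
\begin{equation}\label{eq:1d}
\sum_{k\ge1}(1-k^2/y^2)_+^2\le\tfrac8{15}\bigl(y-\tfrac78\bigr)_+,\qquad y>0 .
\end{equation}
It is trivial for $y\le1$. For $1\le y\le5/3$ we use that $x(1-x)(1+x)^2<5/8$ on $[0,1]$. With $x=1/y$ this bounds the sum by $\frac58(y-1)\le\frac8{15}(y-\frac78)$. For $y\ge5/3$ we use Poisson summation, by which the sum equals
\[
\frac{8y}{15}-\frac12+y\sum_{j\ge1}\phi(2\pi jy),\qquad\phi(\xi)=\frac{16\bigl((3-\xi^2)\sin\xi-3\xi\cos\xi\bigr)}{\xi^5}.
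\]
Since $|\phi(\xi)|\le17\xi^{-3}$ for $\xi\ge10$, the last term is at most $17\zeta(3)/(8\pi^3y^2)<1/30$. This proves \eqref{eq:1d}.

The remark after \eqref{eq:AL}, applied to an interval of length $l$, now gives
\[
\sum_{k\ge1}(1-\pi^2k^2/l^2)_+^p\le L_{p,1}\bigl(l-\tfrac{7\pi}8\bigr)_+,\qquad p\ge2 .
\]
For $\omega\in\Sph$ and $y\in\omega^\perp$ let $l(y)$ be the length of $\Omega\cap(y+\R\omega)$. The operator-valued Lieb--Thirring inequality of Laptev and Weidl \cite{LW} (see also \cite{We,GLW}) gives the first inequality in
\[
S_{3/2}(1)\le L_{3/2,n-1}\int_{\{l>0\}}\sum_{k\ge1}\Bigl(1-\frac{\pi^2k^2}{l(y)^2}\Bigr)_{\!+}^{1+n/2}dy\le L_{3/2,n}\int_{\omega^\perp}\Bigl(l(y)-\frac{7\pi}8\Bigr)_{\!+}dy .
\]
The last integral is $|\Omega\ominus K|$ for the segment $K=[0,\frac{7\pi}8\omega]$.

The mean of $(\omega\cdot\nu)_+$ over $\omega\in\Sph$ is $\eta_n/n$, where $\eta_n=\Gamma(\frac n2+1)/(\sqrt\pi\,\Gamma(\frac{n+1}2))$. For a suitable $\omega$, Lemma~\ref{lem:erosion} therefore yields
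\[
q\le\Bigl(1-\frac{7\eta_n}{4n}\,s\Bigr)_{\!+}^n .
\]
The right-hand side is convex in $s$ and equals $1$ at $s=0$, so it suffices to check the other endpoint. For $n=2,3,4,5$ we have $\eta_n=\frac2\pi,\frac34,\frac8{3\pi},\frac{15}{16}$, and $\eta_n>1$ for $n\ge6$. At $s=1/3$ the bound is less than $0.664$ for $n=2$ and $0.624$ for $n=3$. At $s=2/3$ it is less than $0.321$ for $n=4$, $0.292$ for $n=5$, and $e^{-7/6}<1/3$ for $n\ge6$.
\end{proof}

\begin{lemma}\label{lem:heat}
For $\tau>0$ let $Z(\tau)=(4\pi\tau)^{n/2}|\Omega|^{-1}\sum_ke^{-\tau\lambda_k}$. Then
\[
Z(\tau)\le\frac{\pi^2}{2\tau s^2(n+1)(n+2)}\qquad\text{and}\qquad Z(\tau)\le1-2s\sqrt{\frac\tau\pi}+\frac{10\,\tau s^2}{3\pi^2}.
\]
\end{lemma}

\begin{proof}
Let $B$ be a standard Brownian bridge in $\R^n$ on $[0,1]$, and let $K$ be the range of $\sqrt{2\tau}B$. By the Feynman--Kac formula, $Z(\tau)=\mathbb E|\Omega\ominus K|/|\Omega|$. The law of $h_K(\nu)$ does not depend on $\nu$. Lemma~\ref{lem:erosion} and Jensen's inequality thus give
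\begin{equation}\label{eq:heat}
Z(\tau)\le\mathbb E(1-cX)_+^n,\qquad c=2s\sqrt{2\tau}/\pi,
\end{equation}
with $X=\max B_1$. This variable has density $4xe^{-2x^2}\le4x$ on $(0,\infty)$, and the first bound follows.

The volume $|\Omega\ominus K|$ is unchanged when $K$ is translated, even by a random vector. So \eqref{eq:heat} also holds with $X=\max B_1-\int_0^1B_1\ge0$. By Vervaat's theorem \cite{Ve}, this variable is distributed as the area under a normalized Brownian excursion. Its moments are $\mathbb EX=\sqrt{\pi/8}$ and $\mathbb EX^2=5/12$, see \cite{Ja}. The second bound follows from $(1-cX)_+^n\le(1-cX)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
By \eqref{eq:HP} we have $\lambda_1\ge s^2$, so $q=0$ if $s\ge1$. Let $s<1$. We apply $(1-\lambda)_+^\alpha\le(\alpha/(e\tau))^\alpha e^{\tau(1-\lambda)}$ with $\alpha=3/2$, and also with $\alpha=1/2$ after estimating $(1-\lambda_k)_+^{3/2}\le(1-s^2)(1-\lambda_k)_+^{1/2}$. This gives
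\begin{equation}\label{eq:qheat}
q\le\frac{\Gamma(\frac{n+5}2)}{\Gamma(\frac52)}\,\frac{e^\tau}{\tau^{n/2}}\,Z(\tau)\,\min\Bigl\{\Bigl(\frac3{2e\tau}\Bigr)^{3/2},\ \frac{1-s^2}{\sqrt{2e\tau}}\Bigr\}.
\end{equation}

Let $n\ge4$ and $s\ge2/3$, and take $\tau=(n+3)/2$. We use the second entry of the minimum, the first bound in Lemma~\ref{lem:heat}, and Stirling's inequality $\Gamma(\tau+1)\le\sqrt{2\pi\tau}\,(\tau/e)^\tau e^{1/(12\tau)}$. The result is
\[
\frac q{1-s}\le\frac{2\pi^2e^{1/42}}{3\sqrt{2e}}\cdot\frac{1+s}{s^2}\cdot\frac{\sqrt{n+3}}{(n+1)(n+2)}\le2.9\cdot\frac{15}4\cdot\frac{\sqrt7}{30}<1 .
\]

Let $n\in\{2,3\}$ and $s\ge1/3$, and take $\tau=3$. By \eqref{eq:qheat} and the second bound in Lemma~\ref{lem:heat},
\[
q\le P(s)\min\{1.38,\ 4.33\,(1-s^2)\},\qquad P(s)=1-2\sqrt{3/\pi}\,s+10s^2/\pi^2 .
\]
The polynomial $P$ is convex, with $P(1/3)<0.462$, $P(3/4)<0.105$ and $P(1)<0.06$. On $[1/3,3/4]$ we have $1.38\,P(s)\le1-s$, since this holds at both endpoints. On $[3/4,1)$ we have $q\le0.105\cdot8.66\,(1-s)<1-s$. Together with Lemma~\ref{lem:small}, this proves \eqref{eq:sharp}.

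If $\Lambda>\pi^2/(4r_\Omega^2)$, the bracket in \eqref{eq:sharp} is positive by \eqref{eq:HP}. Hence $C(\sigma,n)\ge\pi L_{\sigma,n}/(2nL_{\sigma,n-1})$, which is the stated value. The opposite inequality is Larson's \cite{Lar}: the right-hand side of \eqref{eq:twoterm} must be non-negative when $\Omega$ is the unit ball and $\Lambda\downarrow\pi^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Put $D_\sigma(E)=(L_{\sigma,n}|\Omega|E^{\sigma+n/2}-S_\sigma(E))/\Gamma(\sigma+1)$. By Theorem~\ref{thm:half}, $D_{1/2}\ge0$. Let $1/2<\sigma<3/2$, and scale so that $\Lambda=1>\pi^2/(4r_\Omega^2)$. Since $(1-E)^{\sigma-3/2}\ge1$ on $(0,1)$, two applications of \eqref{eq:AL} and part (i) give
\[
\Gamma(\sigma-\tfrac12)\,D_\sigma(1)=\int_0^1(1-E)^{\sigma-3/2}D_{1/2}(E)\,dE\ge D_{3/2}(1)\ge\frac{\pi|\partial\Omega|}{2n\,(4\pi)^{n/2}\,\Gamma(\frac{n+5}2)} .
\]
This is \eqref{eq:explicit}.

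Theorem~\ref{thm:half} also shows that $\sigma_n\le1/2$. Suppose that $\sigma_n=1/2$. Since $\sigma_{n-1}<1$, Theorem~\ref{thm:FL}(a) would then provide a case of equality in \eqref{eq:Berezin} at $\sigma=1/2$. This contradicts the strict inequality in Theorem~\ref{thm:half}, so $\sigma_n<1/2$.

For $\sigma>\sigma_n$ we apply Theorem~\ref{thm:FL}(b), in which we may assume that $c\le\pi L_{\sigma,n}/(2n)$. By \eqref{eq:HP} the positive part can then be omitted for $\Lambda>\pi^2/(4r_\Omega^2)$. Hence $C(\sigma,n)>0$.
\end{proof}

\section{Lower bounds for individual eigenvalues}\label{sec:ind}

Write $\lambda_k^{\mathrm W}=(k/(L_{0,n}|\Omega|))^{2/n}$ for the value predicted by Weyl's law. The Li--Yau inequality \cite{LY} gives $\lambda_k\ge\frac n{n+2}\lambda_k^{\mathrm W}$. The bounds derived in \cite{Lar} from Riesz means of order $3/2$ improve on this only for a bounded range of $k$. Passing to order $1/2$ changes the leading coefficient.

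\begin{corollary}
Let $\Omega$ be as in Theorem~\ref{thm:half}. For every $k\ge1$,
\[
\lambda_k>\frac n{(n+1)^{1+1/n}}\Bigl(\frac k{L_{1/2,n}|\Omega|}\Bigr)^{2/n}.
\]
\end{corollary}

\begin{proof}
For $\Lambda=(1+1/n)\lambda_k$ we have $k(\lambda_k/n)^{1/2}\le S_{1/2}(\Lambda)$. Apply Theorem~\ref{thm:half} and solve for $\lambda_k$.
\end{proof}

For $n=3$ this reads $\lambda_k>(3/\pi^2)^{1/3}\lambda_k^{\mathrm W}$. The coefficient is $0.672\ldots$, compared with $3/5$ in the Li--Yau inequality.

\end{document}
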